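\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bg}{\mathbf{g}}

\title{Semiclassical limit of Liouville Quantum Gravity\\ at the Seiberg bound and at the boundary of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limit $\gamma\to0$ of Liouville Quantum Field Theory on surfaces with cusps and on degenerating surfaces. On the sphere, with vertex operators that saturate the Seiberg bound, the field converges to the hyperbolic metric with cusps, as conjectured by David, Kupiainen, Rhodes and Vargas, and its fluctuations converge to a massive free field. Inside a cusp this picture breaks down at depth $\gamma^{-2}$, where we identify a non Gaussian limit. The partition function is insensitive to the breakdown. In every genus and for any number of cusps it is equivalent, after normalization, to $\zeta(2)^{-1/2}$, where $\zeta$ is the Selberg zeta function of the surface, uniformly on the whole moduli space. The proofs combine log-concavity with exact formulas for exponential functionals of Brownian motion.
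\end{abstract}

\noindent{\bf Key words or phrases:} Liouville Quantum Gravity, semiclassical limit, Gaussian multiplicative chaos, cusp singularity, uniformization, moduli space, Selberg zeta function.

\tableofcontents

\section{Introduction and main results}

Liouville Quantum Field Theory (LQFT) was conceived as a quantum version of the uniformization of Riemann surfaces. This paper recovers the classical theory, with its first quantum correction, for all hyperbolic surfaces of finite area. We first recall the construction and the known results, and then state ours.

\subsection{Summary of LQFT and of its semiclassical limit}

The theory has parameters $\gamma\in(0,2)$, $\mu>0$ and $Q=\frac2\gamma+\frac\gamma2$. In a background metric $h$ with scalar curvature $R_h$, it gives a field $X$ the formal weight
$$\exp\Big(-\frac1{4\pi}\int\big(|\nabla X|^2+QR_hX+4\pi\mu e^{\gamma X}\big)\,dv_h\Big).$$
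It was constructed on the sphere in \cite{DKRV1}, with vertex operators $e^{\alpha_iX(z_i)}$ below the Seiberg bound $\alpha_i<Q$, and in genus at least two in \cite{GRV}. The case $\alpha_i=Q$, that of $Q$-punctures, is the subject of \cite{DKRV2}.

Let $g_0$ be the round metric on $\S^2$, $X_0$ the Gaussian Free Field (GFF) with zero mean, $G$ its covariance and $M_\gamma$ its chaos measure. Take distinct points $z_1,\dots,z_N$ and weights with $\alpha_i=Q$ for $i\le n$, $\alpha_i<Q$ for $i>n$, and $\sigma:=\sum_i\alpha_i-2Q>0$. Put $H=\sum_i\alpha_iG(\cdot,z_i)$, and let $\Omega_\epsilon$ be the complement of the discs of radius $\epsilon$ around $z_1,\dots,z_n$. By \cite{DKRV2} the limit
\begin{equation}\label{Pi}
\Pi_{\alpha,z}(F)=K(z)\lim_{\epsilon\to0}\big(\ln\tfrac1\epsilon\big)^{n/2}\int_\R e^{\sigma c}\,\E\Big[F(c+X_0+H)\,e^{-\mu e^{\gamma c}\int_{\Omega_\epsilon}e^{\gamma H}dM_\gamma}\Big]dc
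\end{equation}
exists for bounded continuous $F$ on $H^{-1}(\S^2)$, and $\Pi_{\alpha,z}(1)>0$.\footnote{This is the definition of \cite{DKRV2} after the Girsanov transform. We write $H$ in place of its circle average regularization, which has the same limit.} Here
$$\ln K(z)=\sum_i\big(\tfrac{Q\alpha_i}2-\tfrac{\alpha_i^2}4\big)\ln g_0(z_i)+\tfrac12\sum_{i\ne j}\alpha_i\alpha_jG(z_i,z_j)+\tfrac{\ln2-1/2}2\sum_i\alpha_i^2 .$$
The normalized functional is the law $\P_{\alpha,z}$ of the field $X$. The semiclassical regime is $\gamma\to0$ with
\begin{equation}\label{regime}
\mu=\frac1{\pi\gamma^2},\qquad \alpha_i=Q\ \ (i\le n),\qquad \alpha_i=\frac{\chi_i}\gamma\ \ (i>n),
\end{equation}
where the $\chi_i<2$ are fixed. We set $\chi_i=2$ for $i\le n$ and assume $\sum_i\chi_i>4$. Another constant in $\mu$ only shifts the field. There is a unique conformal metric $g$ of Gauss curvature $-1$ with cusps at $z_1,\dots,z_n$ and conical singularities $|z-z_i|^{-\chi_i}|dz|^2$ at the other points \cite{Heins}. Remark 4 of \cite{DKRV2} conjectures that $\gamma X$ converges to the logarithm of this metric.

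Lacoin, Rhodes and Vargas proved this for $n=0$, together with Gaussian fluctuations and the asymptotics of $\Pi_{\alpha,z}(1)$ \cite{LRV2}, after treating the disc in \cite{LRV1}. Later works concern boundary LQFT \cite{Cercle}, higher dimensions \cite{GKS} and quantum discs \cite{FT}. A formal expansion on compact surfaces was developed in \cite{TT}. To our knowledge no previous result covers cusps, which are the case of Poincar\'e's uniformization problem, or allows the surface to degenerate as $\gamma\to0$.

These two situations have the same difficulty. A cusp is conformally a half-cylinder with metric $s^{-2}(ds^2+d\theta^2)$, and the radial part of the GFF is a Brownian motion $B_s$. The quadratic approximation of the potential is $\int^\infty s^{-2}(B_s^2-s)\,ds$, which diverges, so the expected limit is singular with respect to the GFF. Worse, $\gamma B_s$ is of order one at $s\approx\gamma^{-2}$, and there the quadratic approximation is false. The same happens in the collar of a closed geodesic of length $\lesssim\gamma^2$.

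\subsection{Main Results}

Our first result proves the conjecture. Write $\bar v$ for the mean of $v$ in the metric $g_0$, and define the classical action
$$\mathcal A=\min_{v\in H^1(\S^2)}\Big\{\frac1{4\pi}\int|\nabla v|^2dv_{g_0}-\Big(\sum_i\chi_i-4\Big)\bar v+\frac1\pi\int e^{v+\sum_i\chi_iG(\cdot,z_i)}dv_{g_0}\Big\}-\lim_{\gamma\to0}\gamma^2\ln K(z).$$

\begin{theorem}\label{th1}
In the regime \eqref{regime}, the following hold under $\P_{\alpha,z}$ as $\gamma\to0$.
\begin{enumerate}
\item $\gamma X\to\ln(g/g_0)$ in probability in $H^{-1}(\S^2)$.
\item On every open set whose closure avoids $z_1,\dots,z_n$, the field $X-\gamma^{-1}\ln(g/g_0)$ converges in total variation to the centered Gaussian field with covariance $2\pi(\Delta_g+2)^{-1}$.
\item $e^{\mathcal A/\gamma^2}\Pi_{\alpha,z}(1)$ converges to a limit in $(0,\infty)$.
\end{enumerate}
\end{theorem}

The second result describes the inside of a cusp. Use the coordinates in which $g=s^{-2}(ds^2+d\theta^2)$. Let $y(s)$ be the average over $\theta$ of the Liouville field $X+\frac Q2\ln g_0$, where $g_0$ now denotes the density of the round metric in these coordinates. Classically $e^{-\gamma y(s)/2}=s$.

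\begin{theorem}\label{th2}
In the regime \eqref{regime}, with $B$ a standard Brownian motion,
$$\Big(\tfrac{\gamma^2}4\,e^{-\frac\gamma2y(4t/\gamma^2)}\Big)_{t>0}\longrightarrow\Big(\int_0^te^{2B_u-B_t}\,du\Big)_{t>0}$$
in law, for uniform convergence on compact subsets of $(0,\infty)$.
\end{theorem}

We now come to the main result. Let $\mathcal M_{\bg,n}$ be the moduli space of complete hyperbolic surfaces $(\Sigma,g)$ of genus $\bg$ with $n$ cusps, and put $|\chi|=2\bg-2+n>0$. Let $\Sigma_S$ be $\Sigma$ without the parts $\{s>S\}$ of its cusps. Let $g_*$ be the smooth metric on the compactification obtained by replacing each $\{s>4\}$ by a fixed rotationally symmetric conformal cap, and put $\mathcal D(\Sigma)=({\rm Vol}(g_*)/\det'\Delta_{g_*})^{1/2}$. With $\mu=1/\pi\gamma^2$, the partition function in the hyperbolic metric is
\begin{equation}\label{Z}
Z_{\gamma,S}(\Sigma)=\mathcal D(\Sigma)\,S^{n/2}\int\exp\Big(\frac Q{2\pi}\int_\Sigma\varphi\,dA-\mu M^g(\varphi,\Sigma_S)\Big)\bP(d\varphi).
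\end{equation}
Here $\bP$ is the GFF with a Lebesgue distributed constant, $M^g$ is its chaos measure and $dA$ is the hyperbolic area (see Section \ref{sec:back}). For $n=0$ there is no cutoff, and \eqref{Z} is the partition function of \cite{GRV}. For $n>0$ the field $\varphi+\frac Q2\ln g$ has a $Q$-puncture at each cusp, and $S^{n/2}$ is the renormalization of \eqref{Pi}. The Selberg zeta function is
$$\zeta_\Sigma(s)=\prod_\ell\prod_{j\ge0}\big(1-e^{-(s+j)\ell}\big),$$
where $\ell$ runs over the lengths of the oriented primitive closed geodesics.

\begin{theorem}\label{th3}
There are constants $A,B>0$ such that, for every $(\bg,n)$ with $|\chi|>0$,
$$\lim_{\gamma\to0}\ \sup_{\Sigma\in\mathcal M_{\bg,n}}\ \limsup_{S\to\infty}\ \left|\frac{Z_{\gamma,S}(\Sigma)}{2\pi\,(Ae^{-2/\gamma^2})^{|\chi|}\,B^n\,\zeta_\Sigma(2)^{-1/2}}-1\right|=0 .$$
\end{theorem}

\noindent{\bf Remark 1.} {\it The supremum is over a non compact space, on which $\zeta_\Sigma(2)^{-1/2}$ is unbounded: each short geodesic contributes a factor of order $\ell^{3/2}e^{\pi^2/6\ell}$ \cite{Wolpert}. Thus for each small $\gamma$ the theorem gives matching upper and lower bounds at all boundary strata. Upper bounds there were the main step of \cite{GRV}, and the exponent $3/2$ occurs in the fusion asymptotics of \cite{BW}.}

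\medskip
\noindent{\bf Remark 2.} {\it Uniformity allows one to integrate over moduli. For $n=0$, $\zeta_\Sigma(2)$ is the ghost determinant, up to a constant. The measure $Z_\gamma(\Sigma)^2\zeta_\Sigma(2)\,d\Sigma$, with $d\Sigma$ the Weil--Petersson volume, is finite for small $\gamma$. Once normalized, it converges in total variation to the Weil--Petersson probability measure.}

\medskip
\noindent{\bf Remark 3.} {\it The Gaussian answer in Theorem \ref{th3} survives in regions where the field is not Gaussian. The reason is an exact cancellation in a one dimensional integral (Lemma \ref{radial}). It is the counterpart of the one-loop exactness of the Schwarzian theory \cite{SW}, which was related to a limit of LQFT in \cite{MTV}.}

\medskip
\noindent{\bf Remark 4.} {\it We obtain no rate of convergence and no uniformity in $(\bg,n)$. The limit $S\to\infty$ at fixed $\gamma$ was constructed in \cite{DKRV2} on the sphere. Theorem \ref{th3} is stated so as not to require its existence in other genera.}

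\section{Background and notations}\label{sec:back}

\noindent{\bf Basic notations.} Laplacians are nonnegative. The Dirichlet form $D(u,v)=\frac1{2\pi}\int\nabla u\cdot\nabla v$ is conformally invariant, and $D(u)=D(u,u)$. We write $\lambda=4/\gamma^2$, and $\|\cdot\|$ for the total variation norm. The parameter $\gamma$ is always small.

\medskip\noindent{\bf Cusps and collars.} In a cusp, and in the collar of a closed geodesic of length $2\pi a$, the metric is $\rho(s)(ds^2+d\theta^2)$ with $\theta\in\R/2\pi\mathbb Z$ and
\begin{equation}\label{rho}
\rho(s)=s^{-2},\qquad\text{respectively}\qquad\rho(s)=\frac{a^2}{\sin^2(as)}.
\end{equation}
In both cases $(\ln\rho)''=2\rho$. Without conical points, the cusps $\{s\ge4\}$ and the collars $\{4\le s\le\pi/a-4\}$ of the geodesics shorter than $1/2$ are embedded and disjoint \cite[Chapter 4]{Buser}. With conical points, a cusp has this form for $s$ large.

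\medskip\noindent{\bf Gaussian free fields.} On the compactification $\bar\Sigma$, let $\bP$ be the law of $c+X$, where $c$ has Lebesgue measure and $X$ is a GFF with covariance $2\pi\Delta^{-1}$. It depends only on the conformal class \cite{GRV}. For $h\in H^1(\bar\Sigma)$ the Cameron--Martin formula is
\begin{equation}\label{CM}
\int F(\varphi)\,\bP(d\varphi)=\int F(\psi+h)\,e^{-D(h,\psi)-D(h)/2}\,\bP(d\psi).
\end{equation}

\noindent{\bf Gaussian multiplicative chaos.} With $\varphi_\epsilon$ the circle average of radius $\epsilon$ in a metric $h$, set
$$M^h(\varphi,dx)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma\varphi_\epsilon}\,dv_h,\qquad[\varphi^2]_h=\lim_{\epsilon\to0}(\varphi_\epsilon^2+\ln\epsilon).$$
For small $\gamma$ the limits hold in $L^2$ for each value of $c$. One has $M^{\rho h}=\rho^{\gamma Q/2}M^h$ and $[\varphi^2]_{\rho h}=[\varphi^2]_h+\frac12\ln\rho$.

\medskip\noindent{\bf Convex functionals.} Let $V$ be the sum of a linear functional and of the integral of a nonnegative weight against $M^h$ or $[\varphi^2]_h$. Evaluate it on $f+Y$, where $Y$ is Gaussian and $f$ is a bounded function. Its conditional expectations given finitely many Gaussian coordinates are jointly convex in $f$ and these coordinates, and they converge to $V$. By Pr\'ekopa's theorem (see \cite{BL}), the maps
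\begin{equation}\label{prekopa}
(f,t)\mapsto\P\big(V(f+Y)\le t\big)\qquad\text{and}\qquad f\mapsto\E\,e^{-V(f+Y)}\qquad\text{are log-concave.}
\end{equation}
The first statement passes to limits in probability, and the second follows from it by integration against $e^{-t}dt$.

\section{Partition of the surface}

We put the three theorems in one framework and reduce them to a comparison with the massive free field.

\subsection{The main estimate}

Let $(\Sigma,g)$ be hyperbolic, with $n$ cusps and possibly conical points. Let $\hat g$ be a conformal metric on $\Sigma$ that is smooth, also at the conical points, and equals $ds^2+d\theta^2$ far in the cusps. Write $\hat R$ for its curvature and $\rho=g/\hat g$, which agrees with \eqref{rho} where $\hat g$ is cylindrical. Define
\begin{align}
V_{\gamma,S}(\psi)&=\frac1{\pi\gamma^2}\Big(\int_{\Sigma_S}\rho\,dM^{\hat g}(\psi)-\int_\Sigma(1+\gamma\psi)\,dA\Big)+\frac\gamma{8\pi}\int_\Sigma\hat R\psi\,dv_{\hat g},&\Lambda_{\gamma,S}&=S^{n/2}e^{-V_{\gamma,S}}\,\bP,\label{V}\\
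V_{0,S}(\psi)&=\frac1{2\pi}\int_{\Sigma_S}[\psi^2]_{\hat g}\,dA,&\Lambda_{0,S}&=(2S/3)^{n/2}e^{-V_{0,S}}\,\bP.\nonumber
\end{align}
We consider $\gamma_k\to0$ and a sequence of surfaces of one of two kinds.
\begin{itemize}
\item[(A)] The surface and $\hat g$ are fixed. Conical points are allowed.
\item[(B)] The surfaces lie in $\mathcal M_{\bg,n}$. A fixed number of simple closed geodesics, called pinching, have lengths tending to $0$, and the lengths of the others are bounded below. In the cusps and pinching collars, $\hat g$ passes from $g$ to $ds^2+d\theta^2$ between depths $4$ and $5$, by a fixed cutoff applied to the logarithm of the density. Elsewhere $\hat g=g$.
\end{itemize}
Every sequence in $\mathcal M_{\bg,n}$ has a subsequence of kind (B). We mostly omit the index $k$.

Fix an integer $L\ge36$, so large that $\hat g$ is cylindrical beyond depth $L-1$. The {\it tubes} are the cusps $\{s>L\}$ and the pinching collars $\{L<s<\pi/a-L\}$. A collar has length $T=\pi/a-2L\to\infty$. The {\it core} $\cC_L$ is the complement of the tubes. For fixed $L$, its components have geometry and diameter bounded uniformly in $k$.

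\begin{proposition}\label{main}
There are $S_k^0$ such that, whenever $S_k\ge S_k^0$,
$$\Lambda_{\gamma_k,S_k}(1)/\Lambda_{0,S_k}(1)\to1,$$
and for each $L$ the total variation distance between the laws of $\psi|_{\cC_L}$ under the two normalized measures tends to $0$. Moreover, on a fixed surface, $\Lambda_{0,S}(1)$ has a limit in $(0,\infty)$ as $S\to\infty$.
\end{proposition}

The Gaussian integral is computed by the next lemma. Define
$$Z_{0,S}(\Sigma)=\mathcal D(\Sigma)\,(2S/3)^{n/2}\int\exp\Big(-\frac1{2\pi}\int_{\Sigma_S}[\varphi^2]_g\,dA\Big)\bP(d\varphi).$$

\begin{lemma}\label{selberg}
There are $A,B>0$ such that $\lim_{S\to\infty}Z_{0,S}(\Sigma)=2\pi A^{|\chi|}B^n\zeta_\Sigma(2)^{-1/2}$ for all $(\bg,n)$ and $\Sigma\in\mathcal M_{\bg,n}$.
\end{lemma}

\subsection{Proof of Theorem \ref{th3}}

Consider a sequence of kind (B). By \eqref{rho}, $D(\ln\rho)$ and $\int|\ln\rho|\,dA$ are bounded. The curvature equation gives $2\pi D(\ln\rho,\psi)=-2\int\psi\,dA-\int\hat R\psi\,dv_{\hat g}$. Apply \eqref{CM} to \eqref{Z} with $h=-\frac\gamma4\ln\rho$, and use $M^g(\psi+h)=\rho M^{\hat g}(\psi)$. This yields
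\begin{align*}
Z_{\gamma,S}&=\mathcal D\,\exp\Big(-\frac{2|\chi|}{\gamma^2}-\frac{\gamma Q}{8\pi}\int_\Sigma\ln\rho\,dA-\frac{\gamma^2}{32}D(\ln\rho)\Big)\Lambda_{\gamma,S}(1),\\
Z_{0,S}&=\mathcal D\,\exp\Big(-\frac1{4\pi}\int_{\Sigma_S}\ln\rho\,dA\Big)\Lambda_{0,S}(1).
\end{align*}
Since $\gamma Q=2+\gamma^2/2$, Proposition \ref{main} shows that $e^{2|\chi|/\gamma_k^2}Z_{\gamma_k,S_k}/Z_{0,S_k}\to1$ for all sufficiently large choices of $S_k$. If the theorem failed, it would fail along a sequence of kind (B). This contradicts Lemma \ref{selberg}.\qed

\subsection{Proof of Theorem \ref{th1}}

We are in case (A). Put
$$v=\ln\frac g{g_0}-\sum_i\chi_iG(\cdot,z_i),\qquad w=\frac14\ln\frac{\hat g}{g_0}-\frac12\sum_{i\le n}G(\cdot,z_i),\qquad h=\frac v\gamma+\gamma w.$$
The function $w$ is smooth on $\S^2$. The function $v$ is in $H^1(\S^2)$, because it equals $-2\ln s$ plus a smooth function near a cusp and has a Laplacian in some $L^p$, $p>1$, near a conical point. The curvature equations give
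$$D(h,\psi)=-\frac1{\pi\gamma}\int\psi\,dA+\frac\gamma{8\pi}\int\hat R\psi\,dv_{\hat g}+\sigma\bar\psi .$$
The terms of order $1/\gamma$ say that $v$ is a critical point, hence the minimizer, of the convex functional defining $\mathcal A$.

In \eqref{Pi} substitute $c+X_0=\psi+h$ and use \eqref{CM}. The field becomes
\begin{equation}\label{Xpsi}
X=\psi+\frac1\gamma\ln\frac g{g_0}+\frac\gamma4\ln\frac{\hat g}{g_0},
\end{equation}
and $e^{\gamma c+\gamma H}dM_\gamma$ becomes $\rho\,dM^{\hat g}(\psi)$. For $S=\ln\frac1\epsilon$, the set $\Omega_\epsilon$ lies between $\Sigma_{S-C}$ and $\Sigma_{S+C}$. By monotonicity we may therefore use the cutoff $\Sigma_S$, and
$$\Pi_{\alpha,z}=K(z)\exp\Big(\sigma\bar h-\frac{D(h)}2-\frac{A(\Sigma)}{\pi\gamma^2}\Big)\lim_{S\to\infty}\Lambda_{\gamma,S},$$
where $A(\Sigma)$ is the area. The logarithm of the prefactor is $-\mathcal A/\gamma^2+{\rm const}+O(\gamma^2)$. So Proposition \ref{main} gives item 3.

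The normalized $\Lambda_{0,S}$ is the centered Gaussian law with quadratic form $D(u)+\frac1\pi\int_{\Sigma_S}u^2dA$. These forms increase with $S$, so the laws converge weakly to the field with covariance $2\pi(\Delta_g+2)^{-1}$. Total variation distance is lower semicontinuous under weak convergence. Hence Proposition \ref{main} gives item 2 for $\psi$. The last term of \eqref{Xpsi} is, away from the cusps, a Cameron--Martin shift of size $O(\gamma)$, and item 2 follows.

For item 1 we must show that $\gamma\psi\to0$ in $H^{-1}(\S^2)$. Work under the normalized $\Lambda_{\gamma,S}$. As $V_{\gamma,S}$ is convex, the Brascamp--Lieb inequality \cite{BL} bounds the covariance of $\psi-\bar\psi$ by that of the GFF. Differentiating \eqref{CM} in a smooth direction $f$ gives
$$\E\,D(\gamma\psi,f)=-\frac1\pi\,\E\Big[\int_{\Sigma_S}f\rho\,dM^{\hat g}-\int f\,dA\Big]-\frac{\gamma^2}{8\pi}\int\hat Rf\,dv_{\hat g}.$$
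The choice $f=1$ bounds the expected mass, so the right side is at most $C\sup|f|$. Thus $\gamma\E[\psi-\bar\psi]$ has a Laplacian of bounded total mass, and is bounded in $L^2$. It follows that $\E\|\gamma(\psi-\bar\psi)\|^2_{H^{-1/2}}\le C$, uniformly in $\gamma$ and $S$, and so also for $S=\infty$.

By item 2, $\gamma\psi(f)\to0$ in probability for test functions $f$ supported away from the cusps. Taking one with nonzero integral shows that $\gamma\bar\psi$ is tight. Hence $\gamma\psi$ is tight in $H^{-1}(\S^2)$, and any limit is supported by $\{z_1,\dots,z_n\}$. An element of $H^{-1}(\S^2)$ with finite support is zero.\qed

\subsection{The weight of a tube}

In what follows $\gamma$ stands for either $\gamma_k$ or $0$. Split $V_{\gamma,S}$ into its part $V^L_\gamma$ on the core and its parts on the tubes. By the Markov property, in a tube $\psi$ is the sum of the harmonic extension $\hh$ of its boundary values and an independent Dirichlet GFF. Let $\Psi(\hh)$ be the expectation, over the Dirichlet field, of the exponential of minus the tube part. For a cusp we include in $\Psi$ the factor $\sqrt S$, or $\sqrt{2S/3}$ if $\gamma=0$. On the core, $\Lambda_{\gamma,S}$ then has density $e^{-V^L_\gamma}\prod\Psi(\hh)$ with respect to $\bP$.

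Let $\mathbf x$ be the averages of $\psi$ on the boundary circles of the tube: $\mathbf x=x$ for a cusp and $\mathbf x=(x,x')$ for a collar. Put
$$\Psi^\circ(x)=\sqrt L\,e^{-x^2/2L},\qquad\Psi^\circ(x,x')=\frac{\pi L}T\,e^{-(x^2+x'^2)/2L}.$$
Write $\langle\cdot\rangle_s$ for the average over $\theta$, $\hh^\perp=\hh-\langle\hh\rangle_s$, and $d(s)$ for the distance from $s$ to the ends of the tube. With $\gamma_0$ a small absolute constant, set
$$\Xi=\int e^{d(s)}\big\langle(\hh^\perp)^2e^{\gamma_0|\hh^\perp|}\big\rangle_s\,ds .$$

\begin{lemma}\label{tube}
If $S_k\ge S_k^0$, there are log-concave functions $\Psi^-\le\Psi^+$ of $\mathbf x$ such that, for large $k$,
\begin{equation}\label{sandwich}
\Psi^-(\mathbf x)\exp\big(-CL^{-2}e^{\gamma|\mathbf x|}\,\Xi\big)\le\Psi(\hh)\le\Psi^+(\mathbf x),
\end{equation}
and, locally uniformly in $\mathbf x$,
\begin{equation}\label{limits}
\lim_k\Psi^-/\Psi^\circ=1,\qquad\limsup_k\Psi^+/\Psi^\circ\le e^{C/L}.
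\end{equation}
Moreover $\E\,\Xi\le C$ under any centered Gaussian law whose quadratic form is at least $D$. The constant $C$ is absolute.
\end{lemma}

We prove this lemma in Sections \ref{sec:rad} and \ref{sec:lat}. Proposition \ref{main} and Theorem \ref{th2} are proved in Section \ref{sec:glue}, and Lemma \ref{selberg} in Section \ref{sec:selb}.

\section{The radial part}\label{sec:rad}

Given $\mathbf x$, the process $x_s=\langle\psi\rangle_s$ is a standard Brownian motion from $x$ in a cusp, and a Brownian bridge from $x$ to $x'$ in a collar. For $\gamma>0$ put $y_s=x_s+\gamma^{-1}\ln\rho(s)$, so that $\rho e^{\gamma x_s}=e^{\gamma y_s}$. Since $(\ln\rho)''=2\rho$, the Cameron--Martin formula gives
\begin{equation}\label{girs}
\E\Big[\exp\Big(\frac2{\gamma^2}\int\rho\,(1+\gamma x_s)\,ds\Big)F(y)\Big]=\Gamma\;\E'[F(y)].
\end{equation}
Under $\E'$, the process $y$ is a Brownian motion or bridge with end values $\mathbf x+\gamma^{-1}\ln\rho(L)$. The constant is
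\begin{align*}
\Gamma&=\exp\big(\lambda m+2mx/\gamma\big),&m&=1/L,&&\text{for a cusp,}\\
\Gamma&=\exp\big(2\lambda m-\lambda a^2T/2+2m(x+x')/\gamma\big),&m&=a\cot(aL),&&\text{for a collar.}
\end{align*}
To check it, note that $\int\rho$ equals $m$, respectively $2m$, and that $(\ln\rho)'^2=4(\rho-a^2)$, with $a=0$ for a cusp. In both cases $m\to1/L$.

For a cusp we now multiply $\Gamma$ by $\sqrt S$, and all integrals of the potential stop at $s=S$. Define
$$\Psi^-(\mathbf x)=\Gamma\;\E'\exp\Big(-\frac2{\gamma^2}\int e^{\gamma y_s}ds\Big).$$
For $\gamma=0$ define $\Psi^-(\mathbf x)=\E\exp(-\int\rho x_s^2\,ds)$, multiplied by $\sqrt{2S/3}$ for a cusp. These functions are log-concave by \eqref{prekopa}.

\begin{lemma}\label{radial}
If $S_k\ge S_k^0$, then $\Psi^-/\Psi^\circ\to1$ locally uniformly. For a collar, no relation between $\gamma_k$ and $T$ is required.
\end{lemma}

\noindent{\it Proof.} By Lemma \ref{logc}, convergence at rational points suffices. Let first $\gamma>0$. In the time $t=s/\lambda$, the process $\beta=\gamma y/2$ is a standard Brownian motion, and the potential is $\frac{\lambda^2}2\int e^{2\beta}dt$. Put $u=\lambda e^\beta$ at the initial point and $u'=\lambda e^{\beta}$ at the final point. We use two classical formulas, in which $K_\nu$ is the Macdonald function. The first is \cite{RVY}
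\begin{equation}\label{K0}
\lim_{t\to\infty}\sqrt t\;\E\,e^{-\frac{\lambda^2}2\int_0^te^{2\beta}}=\sqrt{2/\pi}\,K_0(u).
\end{equation}
The second is the Kontorovich--Lebedev expansion of the transition density of $\beta$ killed by this potential (see \cite{MY2}):
\begin{equation}\label{KL}
k_t=\frac2{\pi^2}\int_0^\infty e^{-\nu^2t/2}K_{i\nu}(u)K_{i\nu}(u')\,\nu\sinh(\pi\nu)\,d\nu .
\end{equation}

{\it Cusps.} Here $u=\lambda e^{\gamma x/2}/L$. By \eqref{K0}, as $S\to\infty$,
$$\Psi^-(x)\to e^{\lambda/L+2x/\gamma L}\sqrt{2\lambda/\pi}\,K_0(u).$$
Since $K_0(u)\sim\sqrt{\pi/2u}\,e^{-u}$, this tends to $\sqrt Le^{-x^2/2L}$ as $\gamma\to0$. A diagonal choice of $S_k^0$ handles all integers $L$ and all rational $x$.

{\it Collars.} Insert $K_{i\nu}(u)=\frac12\int_\R e^{-u\cosh p+i\nu p}dp$ in \eqref{KL} and integrate over $\nu$. With $\omega=\pi+i(p+p')$ we get
$$\sqrt{2\pi t}\;k_t=\frac1{2\pi t}\iint_{\R^2}\omega\,\exp\Big(\frac{\omega^2}{2t}-u\cosh p-u'\cosh p'\Big)dp\,dp',\qquad t=\frac T\lambda .$$
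The bridge expectation in $\Psi^-$ is this quantity times $e^{(x-x')^2/2T}$, a factor that tends to $1$.

Move the contours to $p=iaL+r$ and $p'=iaL+r'$, which is allowed as $aL<\pi/2$. Then $\omega=aT+i(r+r')$. Since $u=\lambda ae^{\gamma x/2}/\sin(aL)$, the exponent equals
$$\frac{\lambda a^2T}2-\frac{\lambda(r+r')^2}{2T}+E(x,r)+E(x',r'),\qquad E(x,r)=-\lambda me^{\gamma x/2}\cosh r+i\lambda a\big(r-e^{\gamma x/2}\sinh r\big).$$
Put $r=\varrho/\sqrt\lambda$ and $r'=\varrho'/\sqrt\lambda$. As $\gamma\to0$ and $a\to0$,
$$E(x,r)+\lambda m+\frac{2mx}\gamma\longrightarrow-\frac{x^2+\varrho^2}{2L},$$
and the real part of the left side is at most $C-c\varrho^2$. The terms $\lambda a^2T/2$, $-2\lambda m$ and $-2m(x+x')/\gamma$ cancel exactly against $\Gamma$. Also $\omega\to\pi$ and $(\varrho+\varrho')^2/T\to0$. Dominated convergence gives
$$T\,\Psi^-(x,x')\longrightarrow\frac1{2\pi}\cdot\pi\cdot2\pi L\;e^{-(x^2+x'^2)/2L}.$$

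{\it The case $\gamma=0$.} We use the classical expressions of quadratic Brownian functionals through solutions of $f''=2\rho f$. In a cusp take $f(s)=\frac{2S}{3s}+\frac{s^2}{3S^2}$, so that $f(S)=1$ and $f'(S)=0$. The expectation is $f(L)^{-1/2}\exp(x^2f'(L)/2f(L))$, which gives the claim.

In a collar, $f_1=\cot(as)$ and $f_2=1+(\frac\pi2-as)\cot(as)$ are the odd and even solutions about the midpoint. Their Wronskian is $a$, and $f_i'(L)/f_i(L)\to-1/L$ for both. The solution with $f(L)=0$ and $f'(L)=1$ takes the value $2f_1(L)f_2(L)/a\sim T^3/\pi^2L^2$ at the other end. So the expectation is equivalent to $(T^2/\pi^2L^2)^{-1/2}e^{-(x^2+x'^2)/2L}$.\qed

\medskip
The lateral part of the field will force us to truncate the potential. The next lemma shows that paths reaching the truncation level do not contribute. Let $\eta=\eta_k\to0$, $y_*=-\gamma^{-1}\ln L$, and
$$U(y)=(1-\eta)\frac2{\gamma^2}\min(e^{\gamma y},1/L).$$

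\begin{lemma}\label{hit}
For $\gamma=\gamma_k$, locally uniformly in $\mathbf x$,
$$\Gamma\;\E'\big[e^{-\int U(y_s)ds}\,;\ y\text{ reaches }y_*\big]=o(\Psi^\circ).$$
\end{lemma}

\noindent{\it Proof.} Let $B$ be a Brownian motion from an end value $y$ of the path, and $\tau$ its hitting time of $y_*$. For large $k$ we have $0<y_*-y\le C/\gamma$, and $U\ge1$ on $[y_*,\infty)$. Put $w(t,y)=\E_ye^{-\int_0^tU(B)}$. The arcsine law gives $w(t,y_*)\le Ct^{-1/2}$. Hence
$$w(t,y)\le\P_y(\tau>t/2)+w(t/2,y_*)\le C\gamma^{-1}t^{-1/2}.$$
With $\lambda'=\lambda\sqrt{1-\eta}$ and $I_0$ the modified Bessel function,
$$f(y):=\E_ye^{-\int_0^\tau U(B)}=\frac{I_0(\lambda'e^{\gamma y/2})}{I_0(\lambda'L^{-1/2})}\le C\gamma^{-1}e^{-\lambda(L^{-1/2}-2/L)}$$
for large $k$. The function $f$ is increasing, so weighting by $e^{-\int_0^\tau U}/f(y)$ gives $B$ a positive drift. This can only decrease $\tau$. Splitting according to whether $\tau\le t/2$, we obtain
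\begin{equation}\label{hit1}
\E_y\big[e^{-\int_0^tU(B)};\tau\le t\big]\le f(y)\big(w(t/2,y_*)+\P_y(\tau>t/2)\big)\le C\gamma^{-1}f(y)\,t^{-1/2}.
\end{equation}
For a cusp we apply this with $t=S-L$.

For a collar we may assume, by time reversal, that $y_*$ is reached in the first half, where we use \eqref{hit1}. On the third quarter we bound the transition density by $CT^{-1/2}$. The last quarter, run backwards from the end value $y'$, contributes $w(T/4,y')$. After division by the density of the free bridge, the expectation is at most $C\gamma^{-2}f(y)/T$.

Apart from the factor $\sqrt S$, we have $\Gamma\le e^{3\lambda/L}$ for large $k$. So in both cases the ratio to $\Psi^\circ$ is at most $C\gamma^{-3}e^{-\lambda(L^{-1/2}-5/L)}$. This tends to $0$ because $L\ge36$.\qed

\section{Decomposition of the GFF and chaos measure in a tube}\label{sec:lat}

We now prove Lemma \ref{tube}. In the tube
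$$\psi=x_s+\hh^\perp+Y,\qquad\rho\,M^{\hat g}(\psi,\cdot)=e^{\gamma y_s+\gamma\hh^\perp}M(Y,\cdot),$$
where $Y$ is the lateral part of the Dirichlet GFF. It is independent of $(x_s)$ and $\hh$, and its law is rotation invariant. On the infinite cylinder the lateral covariance is $-\ln|1-e^{-|s-s'|+i(\theta-\theta')}|$, and the covariance $G_Y$ of $Y$ is obtained from it by reflections in the ends. Consequently, with $\kappa(s)=\lim_{\epsilon\to0}(\E Y_\epsilon^2+\ln\epsilon)$,
\begin{equation}\label{GY}
\int G_Y\,d\theta=0,\qquad|G_Y|\le Ce^{-|s-s'|}+C\ln_+\frac1{\rm dist},\qquad\kappa\le0,\qquad\int|\kappa|\,ds\le C.
\end{equation}
The mean of $M(Y,\cdot)$ is $e^{\gamma^2\kappa/2}ds\,d\theta$. For large $k$, $\rho\le2L^{-2}$ in the tube.

\subsection{The bound on $\Xi$}

Expand $\hh^\perp=\sum_{j\ne0}(A_je^{-|j|(s-L)}+B_je^{-|j|(L+T-s)})e^{ij\theta}$, with $B_j=0$ in a cusp. A function with these lateral boundary values has energy at least $c\sum|j|(|A_j|^2+|B_j|^2)$. So, under a Gaussian law whose form is at least $D$,
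$${\rm Var}\,\hh^\perp(s,\theta)\le C\sum_{j\ge1}\frac{e^{-2jd(s)}}j=-C\ln\big(1-e^{-2d(s)}\big).$$
For $\gamma_0$ small enough this gives $\E\,\Xi\le C$.

\subsection{The lower bound}

Let $\gamma>0$. We apply Jensen's inequality to $Y$, and use $\kappa\le0$, $\langle\hh^\perp\rangle_s=0$ and $e^u\le1+u+\frac12u^2e^{|u|}$. With \eqref{girs} this gives
$$\Psi(\hh)\ge\Gamma\,\E'\exp\Big(-\frac2{\gamma^2}\int e^{\gamma y_s}ds-\int e^{\gamma y_s}\big\langle(\hh^\perp)^2e^{\gamma|\hh^\perp|}\big\rangle_s\,ds\Big).$$
Apply Jensen's inequality again, under the law of $y$ weighted by the first term. This weight is a decreasing function of the path. Gaussian processes with nonnegative covariances are positively associated \cite{Pitt}. Hence the weighted mean of $e^{\gamma y_s}$ is at most
$$\E'e^{\gamma y_s}\le2L^{-2}e^{\gamma|\mathbf x|}e^{\gamma^2d(s)/2}.$$
This proves the lower bound in \eqref{sandwich}.

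For $\gamma=0$ the radial and lateral parts decouple:
\begin{equation}\label{dec}
\Psi(\hh)=\Psi^-(\mathbf x)\;\E\exp\Big(-\frac1{2\pi}\int\rho\,[(\hh^\perp+Y)^2]\,ds\,d\theta\Big).
\end{equation}
By Jensen's inequality the last factor is at least $e^{-2L^{-2}\Xi}$.

\subsection{The upper bound}

Let $\Psi^+(\mathbf x)$ be the value of $\Psi$ when $\hh^\perp=0$. It is log-concave by \eqref{prekopa}, and $\Psi^+\ge\Psi^-$ by the lower bound.

Fix the radial path, and let $\Phi(\hh^\perp)$ be the expectation over $Y$ of the weight. By \eqref{prekopa}, $\Phi$ is log-concave. It is also invariant under rotations of $\theta$. So it does not decrease when $\hh^\perp$ is replaced by an average of its rotations, and these averages converge to $0$. Therefore
\begin{equation}\label{sym}
\Phi(\hh^\perp)\le\Phi(0).
\end{equation}
Since $\hh^\perp$ is unbounded at the ends, one first proves \eqref{sym} with the potential removed within distance $\epsilon$ of them, and then lets $\epsilon\to0$. For $\gamma=0$ the argument applies directly, with $\hh^\perp\in L^2$. Thus $\Psi\le\Psi^+$.

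It remains to bound $\Psi^+$. Let $\gamma>0$ and $b(s)=\min(e^{\gamma y_s},1/L)$. The potential is at least $W=\frac1{\pi\gamma^2}\int b\,dM(Y)$. By \eqref{GY},
$$\E W=\frac2{\gamma^2}\int b\,e^{\gamma^2\kappa/2}ds\ge\frac2{\gamma^2}\int b\,ds-\frac CL .$$
Put $\tilde b=be^{\gamma^2\kappa/2}$. As $\tilde b$ does not depend on $\theta$, we have $\iint\tilde b\tilde b'G_Y=0$, where the prime denotes evaluation at the second point. The Cameron--Martin gradient of $W$ therefore satisfies
$$\E|\nabla W|^2=\frac1{\pi^2\gamma^2}\iint\tilde b\tilde b'\,G_Y\big(e^{\gamma^2G_Y}-1\big)\le\iint bb'\,G_Y^2e^{\gamma^2|G_Y|}\le C\int b^2ds\le\frac CL\int b\,ds.$$
Lemma \ref{gauss} now gives, for every radial path,
\begin{equation}\label{path}
\E_Y\exp\Big(-\frac1{\pi\gamma^2}\int e^{\gamma y_s+\gamma\hh^\perp}dM(Y)\Big)\le e^{C/L}e^{-\int U(y_s)ds},\qquad\text{with }\eta=C\gamma^2/L .
\end{equation}
Paths that reach $y_*$ contribute $o(\Psi^\circ)$, by Lemma \ref{hit}. On the other paths $U(y)=\frac2{\gamma^2}e^{\gamma(y+\delta)}$, where $\delta=\gamma^{-1}\ln(1-\eta)=O(\gamma/L)$. Translating the path by $\delta$, their contribution is at most
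\begin{equation}\label{shift}
e^{C/L}\,\frac{\Gamma(\mathbf x)}{\Gamma(\mathbf x+\delta)}\,\Psi^-(\mathbf x+\delta)\le e^{C'/L}\,\Psi^-(\mathbf x+\delta).
\end{equation}
Lemma \ref{radial} gives \eqref{limits}.

For $\gamma=0$, apply Lemma \ref{gauss} to $W=\frac1{2\pi}\int\rho[Y^2]$ in \eqref{dec}. Here $\E W\ge-CL^{-2}$ and $\E|\nabla W|^2\le C\int\rho^2\le CL^{-3}$. This completes the proof of Lemma \ref{tube}.\qed

\section{Gluing the tubes to the core}\label{sec:glue}

Fix $L$. Let $\xi$ be the vector of the averages of $\psi$ on the boundary circles of $\cC_L$. If there is no tube, let $\xi$ be the average on some small circle. Under $\bP$, $\xi$ has density $p_ke^{-q_k(\xi)/2}$, where $p_k$ is a constant and $q_k(\xi)$ is the least energy $D(u)$ of a function with averages $\xi(u)=\xi$. Given $\xi$, we have $\psi=h_\xi+\psi^\circ$, where $h_\xi$ is the minimizer and $\psi^\circ$ is the centered Gaussian field with Cameron--Martin space $(\{u:\xi(u)=0\},D)$.

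\subsection{The core}

In this subsection constants may depend on $L$, but not on $k$.

\begin{lemma}\label{core}
For fixed $\xi$,
$$\E\big[\,|e^{-V^L_{\gamma_k}}-e^{-V_0^L}|\ \big|\ \xi\big]\to0.$$
Moreover $e^{-q_k(\xi)/2}\,\E[e^{-V^L_0}|\xi]=c_ke^{-q^*_k(\xi)/2}$, where $c_k$ and the eigenvalues of the quadratic form $q_k^*$ are bounded away from $0$ and $\infty$.
\end{lemma}

\noindent{\it Proof.} We first show that on $\cC_L$
\begin{equation}\label{cov}
|h_\xi|\le C|\xi|,\qquad\E[\psi^\circ_\epsilon(z)\psi^\circ_\epsilon(z')]=\ln_+\frac1{{\rm dist}(z,z')\vee\epsilon}+O(1).
\end{equation}
Work in conformal charts of a fixed small radius $2r$. The function $u_z=\ln_+(r/(|\cdot-z|\vee\epsilon))$ satisfies $\psi_\epsilon(z)-\psi_r(z)=D(\psi,u_z)$. The vector $\xi(u_z)$ is bounded, so there is a function $\tilde u_z$ with $\xi(\tilde u_z)=\xi(u_z)$, supported near the circles and bounded in $C^2$. Write
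$$\psi_\epsilon(z)=D(\psi,u_z-\tilde u_z)+l_z(\psi),\qquad l_z(\psi)=\psi_r(z)+D(\psi,\tilde u_z).$$
The first term vanishes on $h_\xi$. Its covariance is $D(u_z-\tilde u_z,u_{z'}-\tilde u_{z'})$, which has the form stated in \eqref{cov}. The Poincar\'e inequality on the components of $\cC_{L+1}$ gives $|l_z(u)|\le C(|\xi(u)|+D(u)^{1/2})$. This bounds the variance of $l_z(\psi^\circ)$, and also $l_z(h_\xi)$, since $q_k(\xi)\le C|\xi|^2$. The cross covariance is $l_{z'}(u_z-\tilde u_z)$, which is bounded. This proves \eqref{cov}.

Let $G^\circ$ be the covariance of $\psi^\circ$ and $\kappa^\circ=\lim(\E(\psi^\circ_\epsilon)^2+\ln\epsilon)$, which is bounded by \eqref{cov}. In Wick notation,
$$\rho\,dM^{\hat g}(\psi)=e^{\gamma h_\xi+\gamma^2\kappa^\circ/2}:\!e^{\gamma\psi^\circ}\!:dA .$$
Expand $V_\gamma^L$ in Wiener chaos. The components of order $0,1,2$ differ by $O(\gamma)$ in $L^2$ from those of
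$$V_0^L=\frac1{2\pi}\int_{\cC_L}\big(h_\xi^2+\kappa^\circ+2h_\xi\psi^\circ+:\!(\psi^\circ)^2\!:\big)\,dA .$$
The remainder has second moment at most $C\gamma^2\iint|G^\circ|^3e^{\gamma^2|G^\circ|}dA\,dA$. This is $O(\gamma^2)$, also in the presence of conical points, because $\chi_i<2$. Hence $V^L_{\gamma_k}-V_0^L\to0$ in $L^2$.

By \eqref{cov}, $V_0^L$ and its gradient are bounded in $L^2$. So $\E[e^{-3V_0^L}|\xi]$ is bounded, by Lemma \ref{gauss}. The first claim now follows from \eqref{prekopa} and Lemma \ref{UI}.

The second claim is a Gaussian integration. It gives $c_k=\E[e^{-V_0^L}|\xi=0]$, which is bounded above as just seen and below by Jensen's inequality. It also gives
$$q_k^*(\xi)=\min\Big\{D(u)+\frac1\pi\int_{\cC_L}u^2dA:\ \xi(u)=\xi\Big\},$$
which is comparable to $|\xi|^2$ by the trace inequality.\qed

\subsection{Proof of Proposition \ref{main}}

Consider three measures for the field on the core, the products being over the tubes:
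$$\Lambda=e^{-V^L_\gamma}\prod\Psi(\hh)\,\bP,\qquad\Lambda^+=e^{-V^L_\gamma}\prod\Psi^+(\mathbf x)\,\bP,\qquad\nu=e^{-V^L_0}\prod\Psi^\circ(\mathbf x)\,\bP .$$
The first is the restriction of $\Lambda_{\gamma,S}$, and $\Lambda\le\Lambda^+$. The third is a multiple of a centered Gaussian law whose form is at least $D$. We claim that, both for $\gamma=\gamma_k$ and for $\gamma=0$,
\begin{equation}\label{TV}
\limsup_k\|\Lambda-\nu\|/\nu(1)\le C/L,
\end{equation}
where $C$ depends only on the number of tubes.

Divide the three measures by $\nu(1)$. By Lemma \ref{core} we may pass to a subsequence along which the density of $\xi$ under $\nu$ converges to a nondegenerate Gaussian density $f$. The density $f_k$ of $\xi$ under $\Lambda^+$ is log-concave, by \eqref{prekopa}. By Lemmas \ref{core} and \ref{tube}, the limit points of $f_k(\xi)/f(\xi)$ lie in $[1,e^{C/L}]$. Lemma \ref{logc} then bounds $f_k$ by an integrable function, for large $k$. Using Lemmas \ref{core} and \ref{tube} at each fixed $\xi$, and dominated convergence, we obtain
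$$\limsup_k\|\Lambda^+-\nu\|\le e^{C/L}-1.$$

For the lower bound, use \eqref{sandwich} at each fixed $\xi$, where $e^{\gamma|\mathbf x|}\le2$ for large $k$. Lemma \ref{core}, Fatou's lemma and Jensen's inequality give
$$\liminf_k\Lambda(1)\ge\liminf_k\int\exp\Big(-2CL^{-2}\sum\Xi\Big)d\nu\ge1-C'L^{-2}.$$
Since $\|\Lambda^+-\Lambda\|=\Lambda^+(1)-\Lambda(1)$, the claim \eqref{TV} follows.

The measure $\nu$ is the same for $\gamma=\gamma_k$ and $\gamma=0$. So the ratio of the two masses is asymptotically within $C/L$ of $1$, and the two normalized laws are asymptotically within $C/L$ of each other on $\cC_L$. As the cores increase with $L$, letting $L\to\infty$ proves the first two statements.

On a fixed surface $\nu$ does not depend on $k$. Thus \eqref{TV} places the upper and lower limits of $\Lambda_{0,S}(1)$ within a factor $1+O(1/L)$ of $\nu(1)\in(0,\infty)$, for every large $L$. They therefore coincide.\qed

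\subsection{Proof of Theorem \ref{th2}}

By \eqref{Xpsi}, the process $y(s)$ of the theorem is the process $y_s$ of Section \ref{sec:rad}. Fix $L$. By \eqref{TV} and the bound on $\E\,\Xi$, there is $R_L$ such that, with probability at least $1-C/L-o(1)$, the field on the core satisfies $|x|\le R_L$ and $\Xi\le L$ in the given cusp. Condition on such a field.

The weighted measure of the path $y$ has mass $\Psi(\hh)\ge(1-C/L-o(1))\Psi^\circ(x)$, by Lemma \ref{tube}. Let $\mathcal Q$ be the law of Brownian motion from $y_L$ weighted by $\exp(-(1-\eta)\frac2{\gamma^2}\int_L^Se^{\gamma y})$. By \eqref{path}, \eqref{shift} and Lemma \ref{hit}, the weighted measure is bounded above by $(1+C/L+o(1))\Psi^\circ(x)\,\mathcal Q$ plus a measure of mass $o(1)$. Hence the conditional law of $y$ is within $C/L+o(1)$ of $\mathcal Q$ in total variation.

Let $S\to\infty$. By \eqref{K0} and Scheff\'e's lemma, $\mathcal Q$ converges to the Doob transform by $K_0(\lambda'e^{\gamma y/2})$, where $\lambda'=\lambda\sqrt{1-\eta}$. The convergence is in total variation on bounded time intervals. It is locally uniform in the starting point, since the left side of \eqref{K0} is monotone in that point. By lower semicontinuity, the total variation bound passes to $\P_{\alpha,z}$.

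Under the Doob transform, in the time $t=(s-L)/\lambda$, the process $-\ln\lambda'-\gamma y_s/2$ is a diffusion with generator
$$\tfrac12\partial_r^2+\big(\partial_r\ln K_0(e^{-r})\big)\partial_r,$$
started at $\ln(L/\lambda)+o(1)\to-\infty$. Matsumoto and Yor \cite{MY1} proved that $\ln\int_0^te^{2B_u-B_t}du$ is the diffusion with this generator started from $-\infty$. Our process is obtained by shifting theirs by the hitting time of the starting level, and this time tends to $0$. Letting $\gamma\to0$ and then $L\to\infty$ proves the theorem.\qed

\section{The massive free field and the Selberg zeta function}\label{sec:selb}

We prove Lemma \ref{selberg}. For $n=0$ it amounts to the formula of \cite{Sarnak} for $\det(\Delta+2)$. The argument below sorts Brownian loops by homotopy class, as in \cite{WX}. Call a quantity {\it universal} if it has the form $a|\chi|+bn$, where $a,b$ may depend on cutoffs but not on the surface or its topology.

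\medskip\noindent{\bf Reduction to a determinant.} Let $h$ be a smooth metric on $\bar\Sigma$ and $W\ge0$ a bounded nonzero function. For an absolute constant $c_0$,
\begin{equation}\label{det}
\Big(\frac{{\rm Vol}(h)}{\det'\Delta_h}\Big)^{1/2}\int e^{-\frac1{4\pi}\int W[\varphi^2]_h\,dv_h}\,\bP(d\varphi)=2\pi\,e^{c_0\int W dv_h}\,\det(\Delta_h+W)^{-1/2},
\end{equation}
with zeta regularized determinants. Indeed, replace $W$ by $tW$. The logarithmic $t$-derivatives of the integral and of $\det^{-1/2}$ both equal $-\frac12$ times the integral of $W$ against the regularized diagonal of the Green function of $\Delta_h+tW$. One regularization uses circle averages and the other the heat kernel, and they differ by an absolute constant. As $t\to0$, both sides are equivalent to $2\pi({\rm Vol}(h)/\det'\Delta_h)^{1/2}(t\int Wdv_h)^{-1/2}$.

Take $W=2\cdot\mathbf 1_{\Sigma_S}$, and $h=g_S$ equal to $g$ on $\Sigma_{S+1}$ and closed by rotationally symmetric caps that depend only on $S$. The metrics $g_S$ and $g_*$ differ only in the cusps. By Polyakov's anomaly formula, replacing one by the other changes $\ln({\rm Vol}/\det'\Delta)$ by a universal quantity. Therefore
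\begin{equation}\label{red}
\ln\big(Z_{0,S}/2\pi\big)=-\tfrac12\ln\det(\Delta_{g_S}+W)+\text{universal}.
\end{equation}

\noindent{\bf Loops.} Up to universal counterterms, $-\ln\det(\Delta_{g_S}+W)$ is the limit as $\delta\to0$ of
$$\int_\delta^\infty{\rm Tr}\,e^{-t(\Delta_{g_S}+W)}\,\frac{dt}t .$$
This is the mass of the Brownian loops of duration at least $\delta$, weighted by $e^{-\int W}$. We compare it with the loop measure of $(\Sigma,g)$ with $W\equiv2$. There are three kinds of loops.
\begin{enumerate}
\item Loops that avoid $\Sigma_4$. Each lies in one capped cusp, so their mass is universal.
\item Loops that meet $\Sigma_4$ and avoid $\{s\ge5\}$. They have the same mass on both surfaces.
\item Loops that meet both sets. Decomposing them into crossings (see \cite[Section 2]{Dubedat}) gives the finite mass $\sum_{j\ge1}\frac1j{\rm Tr}(PP_S)^j$. Here $P$ is the weighted hitting kernel from $\{s=4\}$ to $\{s=5\}$, and $P_S$ is the one from $\{s=5\}$ to $\{s=4\}$.
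\end{enumerate}
The kernel $P$ is sub-Markov and does not depend on $S$. The kernel $P_S$ multiplies the $j$-th Fourier mode by $f(5)/f(4)\le e^{-|j|}$, where $f$ is the bounded solution of $f''=(j^2+2s^{-2}\mathbf 1_{s<S})f$. So $P_S$ converges uniformly to the corresponding kernel on $\Sigma$, and its total mass stays below a constant less than $1$. Hence the mass of the third kind converges, as $S\to\infty$, to its value on $\Sigma$.

It remains to compute the mass of the loops on $\Sigma$ that meet $\Sigma_4$. We sort them by free homotopy class.
\begin{itemize}
\item The mass of all contractible loops of duration at least $\delta$ is the area $2\pi|\chi|$ times a function of $\delta$. Those contained in a cusp have universal mass. So the contractible loops meeting $\Sigma_4$ have universal mass.
\item Loops homotopic to a nonzero power of the loop around a given cusp correspond to noncontractible loops on the parabolic cylinder $\mathbb H/\mathbb Z$. Those meeting $\Sigma_4$ correspond to the loops not contained in $\{s>4\}$. Their mass is universal.
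\item All other loops meet $\Sigma_4$. The hyperbolic terms of the Selberg trace formula (see \cite{Sarnak,WX}) give, as $\delta\to0$, the mass
$$\sum_\ell\sum_{j\ge1}\frac{e^{-2j\ell}}{j(1-e^{-j\ell})}=-\ln\zeta_\Sigma(2).$$
\end{itemize}
Together with \eqref{red} this gives
$$\ln\big(Z_{0,S}/2\pi\big)=-\tfrac12\ln\zeta_\Sigma(2)+a_S|\chi|+b_Sn+o(1),\qquad S\to\infty .$$
By Proposition \ref{main} the left side converges for every surface. Hence $a_S$ and $b_S$ converge, and Lemma \ref{selberg} follows.\qed

\appendix
\section{Auxiliary lemmas}

The first lemma replaces the lower bounds on the renormalized potential that are usually needed for uniform integrability. That convex functions of a Gaussian have thin lower tails is the theme of \cite{PV}.

\begin{lemma}\label{UI}
Let $V_k,W_k$ be random variables such that $t\mapsto\P(V_k\le t)$ is log-concave, $V_k-W_k\to0$ in probability, $(W_k)$ is tight and $\sup_k\E e^{-3W_k}<\infty$. Then $\E|e^{-V_k}-e^{-W_k}|\to0$.
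\end{lemma}

\noindent{\it Proof.} Choose $t_1$ with $\P(V_k\le t_1)\ge\frac12$ for large $k$. For fixed $t$ we have $\P(V_k\le t)\le Ce^{3t}+o(1)$. So there is $t_0<t_1$ with $\P(V_k\le t_0)\le\frac12e^{-2(t_1-t_0)}$ for large $k$. Log-concavity then gives $\P(V_k\le t)\le Ce^{2t}$ for all $t\le t_0$. Thus $e^{-V_k}$ is uniformly integrable for large $k$, and so is $e^{-W_k}$.\qed

\begin{lemma}\label{gauss}
If $W$ is a convex functional of a Gaussian field, then $\ln\E e^{-W}\le-\E W+\frac12\E|\nabla W|^2$.
\end{lemma}

\noindent{\it Proof.} Conditioning on finitely many coordinates preserves $\E W$ and decreases $\E|\nabla W|^2$. By Fatou's lemma we may therefore assume that $W$ is a function of a standard Gaussian vector $Y$. By Talagrand's inequality \cite{Tal}, $Y$ can be coupled to a vector $Y+u$ with law proportional to $e^{-W}d\P$, in such a way that $\frac12\E|u|^2$ is at most the relative entropy. Hence
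$$-\ln\E e^{-W}\ge\E\big[W(Y+u)+\tfrac12|u|^2\big]\ge\E\big[W(Y)+\nabla W(Y)\cdot u+\tfrac12|u|^2\big]\ge\E W-\tfrac12\E|\nabla W|^2.\qed$$

\begin{lemma}\label{logc}
Let $f_k$ be log-concave on $\R^d$ and let $f$ be a nondegenerate Gaussian function. Suppose that $cf\le\liminf f_k\le\limsup f_k\le Cf$ on a dense set, with $c>0$. Then these bounds hold locally uniformly, and $f_k(\xi)\le C'e^{-|\xi|}$ for large $k$.
\end{lemma}

\noindent{\it Proof.} Concave functions that are bounded at each point of a dense set are locally equi-Lipschitz. This gives the first claim. For $R$ large and then $k$ large, $f_k\le e^{-R}f_k(0)$ on the sphere of radius $R$. Concavity of $\ln f_k$ along rays gives the second claim.\qed

\end{document}
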